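\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dr}{{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\SC}{{\mathcal S}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Tr}{\operatorname{Tr}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The wave trace on a surface]
{The first singularity of the wave trace\\ on a closed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


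\begin{abstract}
We prove that the wave trace of every closed Riemannian surface is singular at the length of its shortest closed geodesic, so that this length is determined by the spectrum of the Laplacian.
\end{abstract}

\maketitle

\section*{Introduction}

Let $M$ be a closed connected $C^\infty$ Riemannian manifold of dimension $n\geq2$, and let $\lambda_j^2$ be the eigenvalues of its Laplacian, with $\lambda_j\geq0$. Our subject is the wave trace
$$
W(t)\ =\ \sum_je^{-it\lambda_j}\,,
$$
which is a tempered distribution on $\R$. Closed geodesics will always be non-constant, and $\ell$ will stand for the least of their lengths, contractible geodesics included.

By the Poisson relation \cite{Ch,DG}, every positive singular point of $W$ is the length of a closed geodesic. The trace formula of \cite{DG} gives the converse for generic metrics. For an arbitrary metric there are two difficulties. Closed geodesics may be so degenerate that no trace formula is available, and geodesics of equal length carry different Maslov factors, so that their contributions may cancel. Colin de Verdi\`ere asked whether $W$ could even be smooth on the whole of $\R\setminus\{0\}$. The question is recorded in \cite[Section 4]{Z} and discussed again in \cite{KKV,KV}. Cancellations do occur: Koval and Vig \cite{KV} have produced them, to any prescribed finite order, in convex planar domains.

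Few results dispense with nondegeneracy. Marvizi and Melrose \cite{MM} and Hezari and Zelditch \cite{HZ} treat certain orbits in convex planar domains, assuming that other orbits have different lengths or that the domain is nearly circular. The work closest to ours is that of Li, Wu and Zhou \cite{LWZ}, who show that $W$ is singular at $\ell$ if $n=3$ and $\ell$ is less than the conjugate radius. Their hypothesis forces the shortest closed geodesics to be local minima of the length, and their proof rests on the positivity of the leading amplitude. On a positively curved sphere no closed geodesic is a local minimum.

We answer Colin de Verdi\`ere's question in dimension two. On every closed surface, with no assumption on the metric or the topology, $\ell$ is the first positive singular point of $W$. In particular, isospectral surfaces have shortest closed geodesics of the same length. For $n\geq3$ we do not settle the question in general. We obtain the same conclusion whenever $\ell$ is less than twice the conjugate radius, which extends the result of \cite{LWZ} to all dimensions under a weaker hypothesis.

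Our treatment of symbols resembles that in Safarov's paper \cite{S}. If one commits to a narrow class of phase functions, the principal symbol of a Fourier integral operator becomes a function with definite values. The symbol of a composition is then the product of the symbols, up to a power of $i$ given by the index of a quadratic form. We use just one phase function, the Riemannian distance, for which the short-time propagator has a positive symbol. Multiplying these symbols, we write the trace as one oscillatory integral over geodesic polygons, with a leading amplitude which is nonnegative everywhere. This allows us to control the {\it argument} of the contribution of a closed geodesic without finding its asymptotics. A geometric argument then shows that, for the shortest closed geodesics of a surface, all the contributions lie in a sector of angle $3\pi/4$.

Section \ref{s:def} describes the length function near a closed geodesic. Section \ref{s:short} contains the geometry, and Section \ref{s:trace} the formula for the trace. The theorems and their proofs are in Section \ref{s:main}.

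\section{Notation and definitions}\label{s:def}

We write $d(x,y)$ for the distance in $M$ and $|c|$ for the length of a curve $c$. Fix a number $r>0$, less than the injectivity radius, such that every ball $B$ of radius $r$ has the following properties.
\begin{itemize}
\item Any two points of $B$ are joined by exactly one geodesic lying in $B$, and this geodesic is minimizing.
\item The squared distance from the centre is strictly convex on $\overline B$.
\end{itemize}
Geodesic arcs of length less than $r$ will be called {\it segments}.

\subsection{Geodesic polygons}

For $N\geq3$, let $X_N$ be the set of points $x=(x_1,\ldots,x_N)\in M^N$ such that $0<d(x_k,x_{k+1})<r$ for all $k$, the indices being taken modulo $N$. We identify $x$ with the closed polygon formed by the segments from $x_k$ to $x_{k+1}$. Its length
$$
L(x)\ =\ \sum_{k=1}^Nd(x_k,x_{k+1})
$$
is a smooth function on $X_N$. The gradient of $L$ with respect to $x_k$ is the sum of two unit vectors, which vanishes only if the polygon is straight at $x_k$. Thus the critical points of $L$ are exactly the polygons which are closed geodesics.

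\subsection{Normal form of the length}

Suppose that $x^0\in X_N$ is a closed geodesic $\gamma$ of length $T$. Near each vertex $x_k^0$ we take Fermi coordinates $(s_k,y_k)\in\R\times\R^{n-1}$ along the corresponding arc of $\gamma$, so that $x^0=(s^0,0)$. For all $s$ close to $s^0$ we have $L(s,0)=T$ and $\dr L(s,0)=0$.

The Hessian of $L(s,\cdot)$ at $y=0$ is the second variation of the length, restricted to broken normal Jacobi fields. Its index and nullity do not depend on $s$ and are equal to the Morse index $m$ and the nullity $\nu$ of $\gamma$ (see, for example, \cite{Kl}). Here $\nu$ is the dimension of the space of periodic normal Jacobi fields, so $0\leq\nu\leq2n-2$. One says that $\gamma$ is nondegenerate if $\nu=0$.

Let $v\in\R^\nu$ be linear coordinates along the kernel of the Hessian at $s^0$. The Morse lemma in the complementary $y$-variables, with parameters $(s,v)$, gives coordinates $(s,u_+,u_-,v)$ near $x^0$ in which $u_-\in\R^m$ and
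\begin{equation}\label{normal}
L\ =\ T\,+\,\tfrac12\,|u_+|^2\,-\,\tfrac12\,|u_-|^2\,+\,f(s,v)\,.
\end{equation}
The set $\{y=0\}$ becomes $\{u_\pm=0,\,v=0\}$, and the nullity is equal to $\nu$ at each of its points. Therefore
\begin{equation}\label{cubic}
f(s,v)\ =\ O(|v|^3)
\end{equation}
uniformly in $s$. If $\nu=0$ then $f\equiv0$.

\begin{definition}\label{d:admissible}
We call $\gamma$ {\it admissible} if, for every $N$ and every $x^0\in X_N$ representing $\gamma$, one of the following conditions holds.
\begin{enumerate}
\item[{\bf(a$_1$)}] $m\leq1$, and $f\geq0$ in a neighbourhood of $(s^0,0)$.
\item[{\bf(a$_2$)}] $m=0$ and $\nu=1$.
\end{enumerate}
\end{definition}

\begin{example}\label{e:minimum}
If $x^0$ is a local minimum of $L$, not necessarily a strict one, then {\bf(a$_1$)} holds with $m=0$. A great circle of the round $2$-sphere satisfies {\bf(a$_1$)} with $m=1$, $\nu=2$ and $f\equiv0$. Condition {\bf(a$_2$)} allows a point of inflection, such as $f=v^3$.
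\end{example}

\section{Shortest closed geodesics on surfaces}\label{s:short}

Throughout this section $n=2$. We shall prove that {\it every} closed geodesic of length $\ell$ is admissible. The tools come from min-max theory. Shortening inside a region with geodesic sides goes back to Birkhoff \cite{B} and Croke \cite{Cr}. The resolution of self-intersections and the use of stationary figures of eight are taken from Calabi and Cao \cite{CC} (see also \cite{NR,Sab}). Since we need a statement about all the shortest geodesics, however degenerate, we give the argument in full.

\subsection{Short curves}

A {\it curve} is a Lipschitz map $\R/\Z\to M$, and curves are close if they are uniformly close. A curve is {\it short} if its length is less than $\ell$. A homotopy is {\it short} if it consists of curves whose lengths have supremum less than $\ell$. Monotone changes of parameter in a short curve are realized by short homotopies within its image.

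If a curve is divided into finitely many arcs of diameter less than $r$, we can replace the arcs by segments and obtain an {\it inscribed polygon} (sides of zero length are allowed here). Replacing larger and larger initial parts of the arcs by segments, we deform the curve into this polygon. The length does not increase during the deformation, and no point moves by more than twice the diameter of its arc.

\begin{lemma}\label{l:local}
Let $c$ be a short curve, or a piecewise geodesic curve of length $\ell$ with a corner, and let $\delta>0$. Then any two short curves sufficiently close to $c$ are joined by a short homotopy in the $\delta$-neighbourhood of the image of $c$. The same is true for maps of the figure of eight of total length less than $\ell$.
\end{lemma}

\begin{proof}
Choose a partition for which the arcs of $c$ are much smaller than $\delta$ and $r$, and the inscribed polygon is short. If $|c|=\ell$, it suffices to put the corner in the interior of an arc. For a figure of eight, include the double point in the partition. A short curve close to $c$ can be deformed into its inscribed polygon for the same partition. We then move the vertices along segments to those of the polygon inscribed in $c$. The length of a polygon depends continuously on its vertices, so this deformation is also short.
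\end{proof}

\begin{lemma}\label{l:barrier}
If an arc of diameter less than $r$ does not meet a closed geodesic $\gamma$, then neither does the segment joining its ends.
\end{lemma}

\begin{proof}
The arc and the segment lie in the ball $B$ of radius $r$ about one of the ends. Suppose that the segment meets a branch of $\gamma$. This branch, continued in both directions until it leaves $B$, divides $B$ into two parts. The ends of the segment are not on $\gamma$, so the segment crosses the branch transversally and exactly once. Hence its ends lie in different parts, and the arc meets $\gamma$.
\end{proof}

\begin{lemma}\label{l:shorten}
Let $U$ be either $M$ or a component of the complement of a closed geodesic. The length of any short curve in $U$ can be made arbitrarily small by a short homotopy in $U$.
\end{lemma}

\begin{proof}
Let $\mu$ be the infimum of the lengths that can be reached, and suppose that $\mu>0$. A minimizing sequence $c_j$, parametrized with constant speed, has a subsequence converging to a $\mu$-Lipschitz curve $c$. Since $\mu<\ell$, the curve $c$ is not a closed geodesic of length $\mu$. Therefore it has an inscribed polygon of length less than $\mu$, and so has $c_j$ for large $j$. By Lemma \ref{l:barrier}, the deformation of $c_j$ into this polygon stays in $U$. This contradicts the definition of $\mu$.
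\end{proof}

\subsection{The parity of a short curve}

By Lemma \ref{l:shorten}, every short curve $c$ can be contracted to a point by a short homotopy, which is a singular disc bounded by $c$. If $p\in M$ does not lie on $c$, we define the {\it parity}
$$
w(c,p)\ \in\ H_2(M,M\setminus\{p\};\Z_2)\ =\ \Z_2
$$
to be the class of this disc, that is, its degree modulo 2 at $p$.

Recall Birkhoff's min-max theorem \cite{B,Kl}. If a family of closed curves of length at most $T$ starts and ends with constant curves and defines a map $S^2\to M$ which is not null-homotopic, then $M$ has a closed geodesic of length at most $T$. Thus two short contractions of $c$ form a null-homotopic sphere, and $w(c,p)$ is well defined.

The parity does not change when $c$ is reversed or is moved by a short homotopy avoiding $p$. From Lemma \ref{l:shorten} we also obtain

\begin{corollary}\label{c:zero}
If a short curve $c$ and a point $p$ lie in different components of the complement of a closed geodesic, then $w(c,p)=0$.
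\end{corollary}

We write $\alpha*\beta$ for the concatenation of two loops with a common base point, and $\beta^{-1}$ for the reversed loop.

\begin{lemma}\label{l:add}
If $|\alpha|+|\beta|<\ell$ and $p$ lies on neither loop, then
$$
w(\alpha*\beta,p)\ =\ w(\alpha*\beta^{-1},p)\ =\ w(\alpha,p)+w(\beta,p)\,.
$$
\end{lemma}

\begin{proof}
Regard $(\alpha,\beta)$ as a map of the figure of eight. It is enough to contract this map by a short homotopy, since the disc swept out by $\alpha*\beta^{\pm1}$ is then the sum, modulo 2, of the discs swept out by $\alpha$ and $\beta$.

Let us minimize the total length over all maps which can be reached by short homotopies. A minimizing sequence, with constant speed on each loop, has a subsequence converging to a map $(\alpha_0,\beta_0)$. By Lemma \ref{l:local}, this map can be reached, and so can all short maps close to it. Hence it is a local minimum of the total length, and each of $\alpha_0$, $\beta_0$ is either constant or a geodesic loop. If exactly one of them is constant, the other is a local minimum among closed curves. It is then a short closed geodesic, which is impossible.

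If neither is constant, variation of the base point shows that the four unit vectors tangent to the loops and pointing away from this point have zero sum. In a plane, a nonzero vector is the sum of at most one unordered pair of unit vectors. It follows that the four vectors form two opposite pairs. Then one of $\alpha_0$, $\alpha_0*\beta_0$ and $\alpha_0*\beta_0^{-1}$ is a short closed geodesic, which is again impossible. Thus both loops are constant.
\end{proof}

The parity of a finite system of short curves is defined as the sum of the parities of its members.

\begin{corollary}\label{c:graph}
Consider a finite graph in $M\setminus\{p\}$ of total length less than $\ell$. All systems of closed curves which pass along each edge exactly once have the same parity at $p$.
\end{corollary}

\begin{proof}
Such a system is determined, up to orientations, by a pairing of the ends of the edges at each vertex. Any two pairings are connected by moves which alter two pairs at one vertex. Such a move affects only two loops $\alpha$, $\beta$ based at this vertex, and replaces one of $\{\alpha,\beta\}$, $\{\alpha*\beta\}$, $\{\alpha*\beta^{-1}\}$ by another. It remains to apply Lemma \ref{l:add}.
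\end{proof}

\subsection{Geodesics which are not local minima}

\begin{proposition}\label{p:simple}
Suppose that a closed geodesic $\gamma$ of length $\ell$ is a limit of short curves. Then $\gamma$ is simple and divides $M$ into two components $M_+$ and $M_-$. Moreover, no short homotopy through curves sufficiently close to $\gamma$ joins a curve lying in $M_+$ to a curve lying in $M_-$.
\end{proposition}

\begin{proof}
Being shortest, $\gamma$ is not an iterate. It therefore has finitely many self-intersection points, and its branches are pairwise transversal at each of them. We call the components of $M\setminus\gamma$ {\it faces}. Since short curves are contractible, $\gamma$ bounds a singular disc. The degree modulo 2 of any such disc changes when we cross an arc of $\gamma$. Thus the faces can be given two colours, so that the colours on the two sides of each arc are different.

Fix points $p_+$ and $p_-$ on the opposite sides of an arc of $\gamma$. If a short curve $c$ is close to $\gamma$, we can add a thin annulus to a disc bounded by $c$ and obtain a disc bounded by $\gamma$. Hence
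\begin{equation}\label{jump}
w(c,p_+)\ \neq\ w(c,p_-)
\end{equation}
for all short curves $c$ sufficiently close to $\gamma$.

Assume that $\gamma$ is not simple, and let $p$ be either of the points $p_\pm$. We shall show that $w(c,p)=0$ for all short $c$ sufficiently close to $\gamma$, contrary to \eqref{jump}.

Around a self-intersection point, the branches of $\gamma$ form sectors of alternating colours, each of angle less than $\pi$. Choose a sector $\Omega$ whose colour differs from that of the face containing $p$. Cutting $\gamma$ at the vertex of $\Omega$, along the two branches which bound $\Omega$, we write $\gamma=\alpha*\beta$. In one of the systems $\{\alpha,\beta\}$ and $\{\alpha*\beta^{-1}\}$, a curve arrives along one side of $\Omega$ and leaves along the other. Denote this system by $\SC$. Let $\SC^\flat$ be obtained from $\SC$ by cutting off this corner with a very small segment across $\Omega$. The total length of $\SC^\flat$ is less than $\ell$.

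A transversal crossing on a surface survives uniformly small perturbations. Consequently, after a change of parameter, $c=\alpha'*\beta'$ with $\alpha'$ and $\beta'$ close to $\alpha$ and $\beta$. By Lemma \ref{l:add}, $w(c,p)$ is the parity of the system formed from $\alpha'$, $\beta'$ in the same way as $\SC$ is formed from $\alpha$, $\beta$. Applying Lemma \ref{l:local} to the curves of $\SC$, we see that $w(c,p)$ is also the parity of $\SC^\flat$.

Now consider the graph formed by $\SC^\flat$. At every vertex, pair the ends of the edges across the sectors which have the colour of $\Omega$. Each curve of the resulting system follows the boundary of a single face of that colour, apart from the cut corner, and this face does not contain $p$. The curve can be pushed into the face with an arbitrarily small change of position and length. By Lemma \ref{l:local} and Corollary \ref{c:zero}, its parity is zero. Corollary \ref{c:graph} now gives $w(c,p)=0$.

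Thus $\gamma$ is simple. Its two sides have different colours, so there are two faces $M_\pm\ni p_\pm$. Let $c$ be short and close to $\gamma$. If $c$ lies in $M_+$ then $w(c,p_-)=0$ by Corollary \ref{c:zero}. If $c$ lies in $M_-$ then $w(c,p_+)=0$, and $w(c,p_-)=1$ by \eqref{jump}. The last assertion follows, because curves close to $\gamma$ avoid $p_-$.
\end{proof}

\begin{proposition}\label{p:admissible}
On a closed surface, every closed geodesic of length $\ell$ is admissible. In particular, its Morse index is at most one.
\end{proposition}

\begin{proof}
Let $x^0\in X_N$ represent such a geodesic $\gamma$. By Example \ref{e:minimum}, we may assume that $x^0$ is not a local minimum of $L$. Then Proposition \ref{p:simple} applies, and we can choose the Fermi coordinates so that $y_k>0$ in $M_+$. The Hessian of $L(s^0,\cdot)$ has the form
$$
Q(y)\ =\ \sum_kc_k\,y_k^2\,-\,2\sum_ke_k\,y_k\,y_{k+1}\,.
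$$
Here $1/e_k$ is the value, at the end of the $k$th side, of the solution of the Jacobi equation with initial data $(0,1)$. The sides are shorter than $r$, so $e_k>0$. Writing $\hat y=(|y_1|,\ldots,|y_N|)$, we obtain $Q(\hat y)\leq Q(y)$.

Suppose that $m=0$. If $\nu=2$, the kernel of $Q$ contains a vector $y\neq0$ with $y_1=0$. Since $Q\geq0$, it also contains $\hat y$, that is,
$$
c_k|y_k|\ =\ e_{k-1}|y_{k-1}|+e_k|y_{k+1}|\qquad\text{for all }k\,.
$$
This gives $y_2=y_3=\dots=0$, a contradiction. Hence either $\nu=0$ and {\bf(a$_1$)} holds, or $\nu=1$ and {\bf(a$_2$)} holds.

Suppose that $m\geq1$. Then $Q(y)<0$ for some $y$ with positive entries. For small $\eps>0$ the polygons $(s^0,\pm\eps y)$ are short, and by Lemma \ref{l:barrier} they lie in $M_\pm$. By Proposition \ref{p:simple}, the set $B\cap\{L<\ell\}$ is not path connected for any sufficiently small neighbourhood $B$ of $x^0$.

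In the coordinates \eqref{normal}, take $B=B_0\times\{|u_-|\leq\delta\}$. Here $B_0$ is a ball about $(s^0,0,0)$ in the variables $(s,u_+,v)$, so small that $\frac12|u_+|^2+f<\frac12\delta^2$ on it. Then
$$
B_0\times\{|u_-|=\delta\}\ \subset\ B\cap\{L<\ell\}\,,
$$
and every point of the second set can be joined to the first, within the second, by increasing $|u_-|$. If $m\geq2$ then the first set is connected, which is impossible. Thus $m=1$ and the first set has two components. If $f(s,v)<0$ for some $(s,0,v)\in B_0$, these components are joined in $B\cap\{L<\ell\}$ by varying $u_-$ alone. This is also impossible, and {\bf(a$_1$)} follows.
\end{proof}

\section{The trace as an integral over polygons}\label{s:trace}

From now on $n\geq2$ is arbitrary. Let $P$ be the nonnegative square root of the Laplacian. Integral kernels are taken with respect to the Riemannian measure.

\subsection{The short-time propagator}

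For $|t|<r$ and $d(x,y)<r$, put
$$
\varphi(t,x;y,\eta)\ =\ \exp_y^{-1}(x)\cdot\eta\,-\,t\,|\eta|\,,\qquad\eta\in T^*_yM\,.
$$
This is a phase function of the class used in \cite{S}, associated with the geodesic flow, and the corresponding principal symbol of $e^{-itP}$ is identically equal to 1. More precisely, up to a smooth function of $(t,x,y)$, the kernel of $e^{-itP}$ in this region is
\begin{equation}\label{parametrix}
(2\pi)^{-n}\int_{T^*_yM}e^{i\varphi(t,x;y,\eta)}\,q(t,x;y,\eta)\,\dr\eta\,,
\end{equation}
where $q$ is a classical amplitude of order zero. Its leading term is $\Theta(x,y)^{-1/2}$, where $\Theta>0$ is the Jacobian of $\exp_y$ at $\exp_y^{-1}(x)$. For $d(x,y)>|t|$ the kernel is smooth. We refer to \cite{LSV} and \cite[Chapter 3]{SV}; these facts also follow from Hadamard's construction \cite[Section 17.4]{H}.

Given $\psi\in C_0^\infty((0,r))$, let
$$
V_\lambda\ =\ \int\psi(t)\,e^{it(\lambda-P)}\,\dr t\,.
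$$
The next statement is \cite[Lemma 5.1.3]{So} with the amplitude made explicit.

\begin{lemma}\label{l:kernel}
As $\lambda\to+\infty$, the kernel of $V_\lambda$ has the uniform asymptotic expansion
$$
\Bigl(\frac\lambda{2\pi}\Bigr)^{\frac{n-1}2}e^{-\frac{i\pi(n-1)}4}\,e^{i\lambda d}\,\sum_{j\geq0}\lambda^{-j}a_j(x,y)\,,\qquad d=d(x,y)\,.
$$
Here $a_0=\psi(d)\,(d^{\,n-1}\Theta)^{-1/2}$, and $a_j$ is a linear combination, with smooth coefficients, of the derivatives $\psi^{(k)}(d)$ with $k\leq2j$.
\end{lemma}

\begin{proof}
Substitute $\eta=\lambda\tau\omega$ in \eqref{parametrix}, where $\tau>0$ and $|\omega|=1$. After multiplication by $\psi(t)e^{i\lambda t}$, the phase is $\lambda$ times
$$
t\,(1-\tau)\,+\,\tau\,\exp_y^{-1}(x)\cdot\omega\,.
$$
Integration by parts in $t$ localizes the integral to a neighbourhood of $\tau=1$. For $t>0$ the only critical point is $t=d$, $\tau=1$, $\omega=d^{-1}\exp_y^{-1}(x)$. The Hessian there is the direct sum of $\left(\begin{smallmatrix}0&-1\\-1&0\end{smallmatrix}\right)$ and the scalar matrix $-d$ of size $n-1$. Its signature is $1-n$, and its determinant has modulus $d^{\,n-1}$. The lemma follows by stationary phase.
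\end{proof}

\subsection{The product}

To keep the lower order terms under control, we shall take
$$
\psi=\psi_0^\kappa\,,\qquad\kappa=4n^2\,,
$$
where $\psi_0\in C_0^\infty((0,r))$ is nonnegative. Let $\rho$ be the $N$-fold convolution of $\psi$ with itself. By the group property,
\begin{equation}\label{I}
I(\lambda)\ :=\ \int\rho(t)\,e^{i\lambda t}\,W(t)\,\dr t\ =\ \Tr V_\lambda^N\,.
\end{equation}
Put $D=N(n-1)$ and $G(x)=\prod_k\psi_0(d(x_k,x_{k+1}))$, so that $G\in C_0^\infty(X_N)$. Multiplying $N$ kernels and integrating, we deduce from Lemma \ref{l:kernel}

\begin{proposition}\label{p:trace}
As $\lambda\to+\infty$,
\begin{equation}\label{trace}
I(\lambda)\ \sim\ \Bigl(\frac\lambda{2\pi}\Bigr)^{D/2}e^{-i\pi D/4}\,\sum_{j\geq0}\lambda^{-j}\int_{X_N}e^{i\lambda L(x)}A_j(x)\,\dr x\,,
\end{equation}
where the $A_j$ are smooth and supported in $\supp G$. The function $A_0$ is the product of $G^\kappa$ and a positive smooth function. For $j<n$, the function $A_j$ is the product of $G^{\kappa-2j}$ and a smooth function.
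\end{proposition}

\begin{remark}
Integrals over broken geodesics were used by Colin de Verdi\`ere \cite{CdV} for the heat kernel in complex time. What matters to us is that $A_0$, the product of the $N$ principal symbols, is nonnegative at all polygons, critical or not. Integrating out the vertices one at a time would produce the index corrections of the composition formula \cite[Theorem 4.1]{S}. We keep the vertices, so that the Maslov factor appears only once, as the index of the Hessian of $L$.
\end{remark}

\section{Singularities of the wave trace}\label{s:main}

\subsection{Statement of the results}

Let $T$ be the length of a closed geodesic, and let $\nu(T)$ be the largest nullity of a closed geodesic of length $T$. We shall consider the following property.
\begin{enumerate}
\item[{\bf(C)}] For every $\chi\in C_0^\infty(\R)$ with $\chi(T)\neq0$,
$$
\limsup_{\lambda\to+\infty}\ \lambda^{-\nu(T)/6}\,\Bigl|\int\chi(t)\,e^{i\lambda t}\,W(t)\,\dr t\,\Bigr|\ >\ 0\,.
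$$
\end{enumerate}
By the Riemann--Lebesgue lemma, {\bf(C)} implies that $W$ is not an integrable function on any neighbourhood of $T$.

\begin{theorem}\label{t:surface}
On every closed Riemannian surface, {\bf(C)} holds for $T=\ell$. Consequently, $W$ is not smooth on $\R\setminus\{0\}$, and
$$
\ell\ =\ \min\,\bigl((0,\infty)\cap\operatorname{sing\,supp}W\bigr)\,.
$$
\end{theorem}

In view of Proposition \ref{p:admissible} and the Poisson relation, Theorem \ref{t:surface} follows from the next result, which is proved in Subsection \ref{s:proof}.

\begin{theorem}\label{t:criterion}
Let $M$ have any dimension $n\geq2$, and let $T$ be the length of a closed geodesic. If all closed geodesics of length $T$ are admissible, then {\bf(C)} holds.
\end{theorem}

\begin{corollary}\label{c:hear}
The spectrum of a closed surface determines $\ell$. It also determines whether or not all closed geodesics of length $\ell$ are nondegenerate.
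\end{corollary}

\begin{proof}
The first assertion is immediate from Theorem \ref{t:surface}. If $\nu(\ell)>0$, the integral in {\bf(C)} is unbounded for every $\chi$ with $\chi(\ell)\neq0$. If $\nu(\ell)=0$, there are finitely many closed geodesics of length $\ell$, and $\ell$ is isolated among the lengths. By the trace formula of \cite{DG}, the integral is then bounded for every $\chi$ supported near $\ell$.
\end{proof}

\begin{corollary}\label{c:higher}
Let $n\geq2$, and let $R\leq\infty$ be the conjugate radius of $M$.
\begin{enumerate}
\item[(1)] If $\ell<2R$ then {\bf(C)} holds for $T=\ell$, and $\ell$ is the first positive singular point of $W$.
\item[(2)] If $R=\infty$ then {\bf(C)} holds for the length of every closed geodesic.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to check that the geodesics in question are local minima of $L$.

(1) We use Klingenberg's lifting argument \cite{Kl}. The injectivity radius is $\min\{R,\ell/2\}=\ell/2$. Suppose that polygons $c_j$ of length less than $\ell$, parametrized with constant speed on $[0,\ell]$, converge to a closed geodesic $\gamma$ of length $\ell$. Then $c_j(t)=\exp_{c_j(0)}v_j(t)$ with $v_j(0)=0$ and $|v_j|<\ell/2$. Since $\ell/2<R$, the curves $v_j$ are uniformly Lipschitz. A subsequence converges to a lift $v$ of $\gamma$ with $v(0)=0$ and $|v|\leq\ell/2$. By uniqueness of lifts, $v(t)=t\,\dot\gamma(0)$ for $t<\min\{R,\ell\}$. This contradicts $|v|\leq\ell/2$.

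(2) A closed geodesic $\gamma$ lifts to a minimizing line in the universal covering. If $c$ is freely homotopic to $\gamma$, comparison of the lifts of their $k$th iterates gives $k|\gamma|\leq k|c|+\mathrm{const}$. Hence $|\gamma|\leq|c|$.
\end{proof}

\subsection{Proof of Theorem \ref{t:criterion}}\label{s:proof}

We shall estimate a Laplace transform of $I(\lambda)$ from above and from below. Constants denoted by $C$ do not depend on $\lambda$ or $\eps$.

\subsubsection{Step 1}

Write $\nu_*=\nu(T)$, and suppose that {\bf(C)} fails for some $\chi$. Choose $N\geq3$ with $T/N<r$. Choose $\psi_0$ positive at $T/N$ and supported so close to this point that $\chi\neq0$ on $\supp\rho$. By \eqref{I}, $I$ is the convolution of the integral in {\bf(C)} with a Schwartz function, because $\rho W=(\rho/\chi)\,\chi W$. That integral is $o(\lambda^{\nu_*/6})$ as $\lambda\to+\infty$ and decreases rapidly as $\lambda\to-\infty$. Therefore $I(\lambda)=o(\lambda^{\nu_*/6})$ as $\lambda\to+\infty$.

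For small $\eps>0$, let
$$
\zeta=\eps\,e^{i\pi/(4n)}\,,\qquad
J(\eps)\ =\ \int_1^\infty e^{i\lambda(\zeta-T)}\,I(\lambda)\,\frac{\dr\lambda}\lambda\,.
$$
Put $h(\eps)=\eps^{-\nu_*/6}$ if $\nu_*>0$, and $h(\eps)=\log(1/\eps)$ if $\nu_*=0$. Our bound on $I$ implies that
\begin{equation}\label{upper}
J(\eps)\ =\ o(h(\eps))\,,\qquad\eps\to0\,.
\end{equation}

\subsubsection{Step 2}

Every point of the compact set $\supp G$ has a neighbourhood in $X_N$ of one of the following types.
\begin{enumerate}
\item[(i)] The function $|L-T|$ is bounded below on it by a positive constant.
\item[(ii)] It contains no critical points of $L$.
\item[(iii)] It carries coordinates \eqref{normal}, and either $m\leq1$ and $f\geq0$ throughout, or $m=0$ and $\nu=1$.
\end{enumerate}
Let $x^*\in X_N$ be a closed geodesic of length $T$ and nullity $\nu_*$, divided into $N$ equal sides. Then $G(x^*)>0$. Choose a finite cover of $\supp G$ by neighbourhoods as above, the first of which is of type (iii) and is centred at $x^*$. Choose smooth functions $\phi_k\geq0$, compactly supported in these neighbourhoods, such that $\sum_k\phi_k>0$ on $\supp G$ and $\phi_1(x^*)>0$. Inserting the partition of unity $\phi_k^\kappa/\sum_l\phi_l^\kappa$, we split the integrals in \eqref{trace} into finitely many pieces.

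Any term which is $O(\lambda^{-1})$ contributes $O(1)$ to $J(\eps)$. This disposes of the pieces of type (ii), and of the remainder left by a sufficiently long partial sum of \eqref{trace}. In a piece of type (i) we integrate first with respect to $\lambda$. This leads to the integrals $\int_1^\infty\lambda^\beta e^{i\lambda\omega}\,\dr\lambda$ with $\omega=L-T+\zeta$, where $\im\omega>0$ and $|\omega|$ is bounded away from zero. Repeated integration by parts shows that they are bounded. Thus only the pieces of type (iii) need be considered.

\subsubsection{Step 3}

In a piece of type (iii), with index $k$, we apply stationary phase in the variables $u=(u_+,u_-)\in\R^{D-\nu}$. The signature of the quadratic form in \eqref{normal} is $D-\nu-2m$. Since $\nu/2-n\leq-1$, the contribution of the piece to $e^{-i\lambda T}I(\lambda)$ is
\begin{equation}\label{piece}
i^{-m}\,e^{-i\pi\nu/4}\,\sum_{j=0}^{n-1}\lambda^{\nu/2-j}\int e^{i\lambda f(s,v)}\,b_j(s,v)\,\dr s\,\dr v\ +\ O(\lambda^{-1})
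\end{equation}
with smooth compactly supported functions $b_j$.

The function $b_0$ is the restriction of $(\phi_kG)^\kappa$ to $\{u=0\}$, multiplied by a positive smooth function. In particular, $b_0\geq0$. The function $b_j$ involves derivatives of order at most $2(j-l)$ of the localized amplitudes $A_l$ with $l\leq j$. By Proposition \ref{p:trace}, it is a smooth multiple of the restriction of $(\phi_kG)^{\kappa-2j}$. As $2j/\kappa<1/(2n)$, we have
\begin{equation}\label{lower-terms}
|b_j|\ \leq\ C\,b_0^{\,\sigma}\,,\qquad\sigma=1-\frac1{2n}\,,\qquad 0\leq j<n\,.
\end{equation}

\subsubsection{Step 4}

Let $J_k(\eps)$ be the contribution of \eqref{piece} to $J(\eps)$. If $\nu=0$ then $f\equiv0$, and
\begin{equation}\label{J0}
J_k\ =\ i^{-m}R_k+O(1)\,,\qquad\text{where}\quad R_k=\log(1/\eps)\int b_0\,\dr s\,.
\end{equation}

Let $\nu\geq1$. For bounded $\omega$ with $\im\omega>0$, the integral $\int_1^\infty\lambda^{\beta-1}e^{i\lambda\omega}\,\dr\lambda$ is equal to
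$$
\Gamma(\beta)\,e^{i\pi\beta/2}\,\omega^{-\beta}+O(1)\qquad\text{if }\beta>0\,,
$$
where $0<\arg\omega<\pi$. It is $O(1+|\log|\omega||)$ if $\beta=0$, and $O(1)$ if $\beta<0$. In particular, it is $O(|\omega|^{-(\nu-1)/2})$ for $\beta=\nu/2-j$ and $j\geq1$. We apply these formulae with $\omega=f+\zeta$, and put
$$
R_k\ =\ \Gamma(\nu/2)\int b_0\,|f+\zeta|^{-\nu/2}\,\dr s\,\dr v\,.
$$
Since $\nu\leq2n$, we have $\nu-1\leq\sigma\nu$. By \eqref{lower-terms} and H\"older's inequality, the terms with $j\geq1$ are bounded by
$$
C\int_{\supp b_0}\bigl(b_0\,|f+\zeta|^{-\nu/2}\bigr)^\sigma\,\dr s\,\dr v\ \leq\ C\,R_k^{\,\sigma}\,.
$$
In the term with $j=0$, the factors $e^{\pm i\pi\nu/4}$ cancel. Hence
\begin{equation}\label{J1}
J_k\ =\ \Gamma(\nu/2)\int i^{-m}\,(f+\zeta)^{-\nu/2}\,b_0\,\dr s\,\dr v\ +\ O(1+R_k^{\,\sigma})\,.
\end{equation}

\subsubsection{Step 5}

We claim that the arguments of the leading term in \eqref{J0} and of the integrand in \eqref{J1} lie in the interval $[-3\pi/4,0]$. Suppose first that $m\leq1$ and $f\geq0$. Then $0<\arg(f+\zeta)\leq\pi/(4n)$, and the inequality $\nu\leq2n-2$ gives
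$$
-\frac{m\pi}2-\frac\pi4\ \leq\ \arg\bigl(i^{-m}(f+\zeta)^{-\nu/2}\bigr)\ \leq\ -\frac{m\pi}2\,.
$$
Otherwise $m=0$ and $\nu=1$, and the argument of $(f+\zeta)^{-1/2}$ lies in $(-\pi/2,0)$ whatever the sign of $f$. This proves the claim.

It follows that
$$
\re\bigl(e^{3\pi i/8}J_k\bigr)\ \geq\ \cos(3\pi/8)\,R_k\,-\,C\,(1+R_k^{\,\sigma})\,.
$$
Since $\cos(3\pi/8)>1/3$ and $\sigma<1$, summation over the pieces of type (iii) yields
\begin{equation}\label{lower}
|J(\eps)|\ \geq\ \frac13\,\sum_kR_k\,-\,C\ \geq\ \frac13\,R_1\,-\,C\,.
\end{equation}

\subsubsection{Step 6}

In the first piece $\nu=\nu_*$, and $b_0$ is positive at the point corresponding to $x^*$. If $\nu_*=0$ then $R_1$ is a positive multiple of $\log(1/\eps)$. If $\nu_*>0$ then, by \eqref{cubic}, $|f+\zeta|\leq C\eps$ for $|v|\leq\eps^{1/3}$. Integrating over this set only, we obtain
$$
R_1\ \geq\ C^{-1}\,\eps^{-\nu_*/2}\,\eps^{\nu_*/3}\ =\ C^{-1}\,\eps^{-\nu_*/6}\,.
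$$
In both cases \eqref{lower} gives $|J(\eps)|\geq C^{-1}h(\eps)$ for small $\eps$. This contradicts \eqref{upper} and proves the theorem.
\qed

\end{document}
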